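# The Pauli–Fierz electron in the ultraviolet limit: exact self-energy asymptotics and failure of mass renormalization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the translation invariant, spinless Pauli–Fierz model at an arbitrary fixed nonzero charge, with bare mass $m$ and ultraviolet cutoff $\Lambda$. We prove that the ground state energy is asymptotic to an explicit constant times $m^{-5/7}\Lambda^{12/7}$. This confirms the exponent conjectured by Lieb and Loss. We also prove that the effective mass satisfies $m_{\rm eff}/m\ge c_\gamma(\Lambda/m)^\gamma$ for every $0\le\gamma<8/7$. In particular $m_{\rm eff}\ge c\Lambda$ for every bare mass, so no choice of $m=m(\Lambda)>0$ keeps the effective mass finite.

## 1. Introduction

### 1.1 The model

On $L^2(\mathbb R^3)\otimes\mathcal F$, where $\mathcal F$ is the photon Fock space, let

$$H_{m,\Lambda}=\frac1{2m}\big(p-eA_\Lambda(x)\big)^2+H_f,\qquad p=-i\nabla_x,\quad H_f=d\Gamma(|k|),$$

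$$A_\Lambda(x)=\sum_{j=1,2}\int\frac{\chi(k/\Lambda)}{\sqrt{2(2\pi)^3|k|}}\,\nu_j(k)\big(\mathrm e^{ik\cdot x}a(k,j)+\mathrm e^{-ik\cdot x}a^*(k,j)\big)\,dk .$$

The $\nu_j(k)$ are polarization vectors. The profile $\chi$ is radial and measurable, with $0\le\chi\le1$, $\chi=1$ near $0$, and $\chi=0$ for $|k|>1$. The sharp cutoff is included, and there is no infrared cutoff. The charge $e>0$ is arbitrary and fixed.

We use two published facts, valid for every charge.

* **(F1)** $H_{m,\Lambda}$ is self-adjoint on $D(p^2)\cap D(H_f)$, and every core for $p^2+H_f$ is a core for it [2].
* **(F2)** With respect to the total momentum $P_{\rm tot}$, it is the direct integral of the operators $\frac1{2m}(P-P_f-eA_\Lambda(0))^2+H_f$, which are self-adjoint on $D(P_f^2)\cap D(H_f)$. Their ground state energies satisfy $E_{m,\Lambda}(P)\ge E_{m,\Lambda}(0)$. This is proved in the source paper [1].

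The function $E_{m,\Lambda}(P)-P^2/2m$ is a finite infimum of affine functions, so it is concave and continuous. Hence

$$\inf\operatorname{spec}H_{m,\Lambda}=E_{m,\Lambda}(0),\qquad 0\le E_{m,\Lambda}(P)-E_{m,\Lambda}(0)\le P^2/m. \tag{1.1}$$

Define $m_{\rm eff}\in(0,\infty]$ by

$$\frac1{m_{\rm eff}}=\limsup_{P\to0}\frac{2\,(E_{m,\Lambda}(P)-E_{m,\Lambda}(0))}{P^2}.$$

This is the usual effective mass whenever the energy is twice differentiable at $0$.

### 1.2 Previous results

The basic renormalization problem for these fiber Hamiltonians is to determine how $E_{m,\Lambda}(0)$ and $m_{\rm eff}$ behave as $\Lambda\to\infty$. The following are the best results known to me. The literature is cited from memory.

**Self-energy.** At fixed mass and charge, Lieb and Loss [3] proved

$$c\Lambda^{3/2}\le E_{m,\Lambda}(0)\le C\Lambda^{12/7}$$

for large $\Lambda$. They conjectured that $12/7$ is the true exponent, and proved this for the model with the $p\cdot A$ term deleted. Bach and Hach [4] found the exact asymptotics of the infimum over *product states* $\phi\otimes\Phi$. For the true energy this is only an upper bound, and the gap between $3/2$ and $12/7$ remained.

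**Effective mass.** At fixed cutoff and small charge, $m_{\rm eff}$ is controlled by Bach, Chen, Fröhlich and Sigal [5] and by Fröhlich and Pizzo [6]. In the expansion of $m_{\rm eff}/m$ in $e^2$, the first coefficient grows like $\log(\Lambda/m)$. Hiroshima and Spohn [7] showed that the second grows like $(\Lambda/m)^{1/2}$.

The renormalization scenario discussed in [7] (see also [8, Ch. 19]) is that $m_{\rm eff}/m\sim(\Lambda/m)^\gamma$ with $\gamma<1$. One could then keep $m_{\rm eff}$ fixed by sending $m\to0$. I know of no earlier proof even that $m_{\rm eff}/m\to\infty$ at fixed charge.

### 1.3 New results

Let

$$c_*=\inf\Big\{\tfrac12\|\nabla\phi\|_2^2+\|\phi\|_1:\ \phi\in H^1\cap L^1(\mathbb R^3),\ \|\phi\|_2=1\Big\},\qquad b=\frac e{(2\pi)^3}\int\chi .$$

By dilation, for every $\beta>0$ we have the sharp inequality

$$\tfrac12\|\nabla u\|_2^2+\beta\|u\|_1\|u\|_2\ge c_*\beta^{4/7}\|u\|_2^2 . \tag{1.2}$$

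Carlen and Loss [9] showed that the best constant in Nash's inequality $\|u\|_2^{10/3}\le C_N\|\nabla u\|_2^2\|u\|_1^{4/3}$ is $C_N=\frac23(\frac52)^{5/3}(\frac{4\pi}3)^{-2/3}\xi^{-2}$. Here $\xi\approx4.4934$ is the first positive root of $\tan\xi=\xi$. Therefore

$$c_*=\min_{t>0}\Big(\frac{t^{-4/3}}{2C_N}+t\Big)=\frac7{10}\Big(\frac{10\pi\xi^3}3\Big)^{2/7}\approx4.96 .$$

**Theorem 1 (self-energy).** *For every $e>0$, as $\Lambda/m\to\infty$,*

$$E_{m,\Lambda}(0)=\big(c_*b^{4/7}+o(1)\big)\,m^{-5/7}\Lambda^{12/7}.$$

*For the sharp cutoff, $b=e/(6\pi^2)$.*

The new part is the lower bound. For the sharp cutoff the upper bound is due to [4]. A short proof for general $\chi$ is included below.

**Theorem 2 (effective mass).** *For every $e>0$ and $0\le\gamma<8/7$ there is $C=C(e,\chi,\gamma)$ such that, for all $m,\Lambda>0$ and $P\in\mathbb R^3$,*

$$0\le E_{m,\Lambda}(P)-E_{m,\Lambda}(0)\le C\Big(1+\frac\Lambda m\Big)^{-\gamma}\frac{P^2}{2m}.$$

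*Consequently $m_{\rm eff}\ge C^{-1}m(1+\Lambda/m)^\gamma$.*

Taking $\gamma=1$ rules out the scenario above.

**Corollary (no mass renormalization).** *At fixed nonzero charge, $m_{\rm eff}\ge c(m+\Lambda)$. For every choice of bare masses $m(\Lambda)>0$, the dispersion relation $E_{m(\Lambda),\Lambda}(P)-E_{m(\Lambda),\Lambda}(0)$ tends to zero locally uniformly in $P$ as $\Lambda\to\infty$.*

### 1.4 Method and credit

Low kinetic energy forces the magnetic field to be unusually small throughout a large region around the electron, which we call the cavity. Lemma 4 makes this quantitative in a gauge invariant way, so the $p\cdot A$ term is never estimated separately. A Hardy inequality in field space gives the exact cost of the cavity, and Theorem 1 follows.

For Theorem 2 we show that the electron is trapped in the cavity and that the field outside looks like the vacuum. The centre of the cavity is then essentially a function of the slow field variables alone. We use it to build a trial state of momentum $P$.

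The use of the uncertainty principle for the field, and the squeezed trial states, go back to [3]. Lemma 4 is in the spirit of vorticity estimates in Ginzburg–Landau theory. I also use IMS localization, the exponential weights of Agmon and Davies, and the standard pull-through formula. The final trial state is an operator analogue of the Kipnis–Varadhan variational bound on a diffusion constant.

## 2. Setting

### Scaling

Put $\varepsilon=m/\Lambda=L^{-7}$. A dilation shows that $H_{m,\Lambda}$ is unitarily equivalent to $(\Lambda^2/m)H$, where

$$H=\tfrac12v^2+\varepsilon H_f,\qquad v=p-A(x),\qquad A=eA_1 .$$

Let $E(P)$ be the fiber energies of $H$, and let $E=E(0)=\inf\operatorname{spec}H$. Then $E_{m,\Lambda}(P)=(\Lambda^2/m)E(P/\Lambda)$. Theorem 1 says that

$$L^2E\to c_*b^{4/7}\qquad(L\to\infty). \tag{2.1}$$

By (1.1), Theorem 2 follows once we show that, for large $L$,

$$E(P)-E\le C\varepsilon^\gamma P^2 . \tag{2.2}$$

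From now on $L$ is large. Constants $c,C>0$ never depend on $L$, on $P$, on the state, or on the field configuration. Operator inequalities are meant as quadratic forms. We write $\langle O\rangle_\Psi=\langle\Psi,O\Psi\rangle$ and $f_z=f(\cdot-z)$.

### The field as a random function

Let $L^2_\perp$ be the space of real, divergence-free, square integrable vector fields. Let $\mathsf P$ be the orthogonal projection onto it, and let $\omega=|\nabla|$. We regard $\mathcal F$ as the Fock space over the complexification of $L^2_\perp$, and $\chi$ as a Fourier multiplier. For $f\in L^2_\perp$ in the appropriate domains, set

$$\mathcal A(f)=2^{-1/2}(a+a^*)(\omega^{-1/2}f),\qquad \pi(f)=i\,2^{-1/2}(a^*-a)(\omega^{1/2}f).$$

Then $i[\pi(f),\mathcal A(g)]=\langle f,g\rangle$ and $\int A\cdot f=e\mathcal A(\chi\mathsf Pf)$.

We use the Schrödinger representation $\mathcal F=L^2(\mu)$. In it the $\mathcal A(f)$ are centred Gaussian variables, and

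$$\langle H_f\rangle_\Phi=\tfrac12\int\|D\Phi\|_2^2\,d\mu ,$$

where $D$ is the gradient determined by $D\mathcal A(f)=f$. Almost surely $A(x)$ is smooth in $x$, with polynomially bounded derivatives. Put

$$B=\operatorname{curl}A,\qquad B^*(z)=\sup_y\,(1+|y-z|)^{-2}|B(y)|.$$

The standard bounds on $a$ and $a^*$ give $|\partial^\alpha B(y)|^2\le C_\alpha(H_f+1)$, uniformly in $y$. Sobolev embedding on unit cubes gives

$$B^*(z)^2\le C\sum_{|\alpha|\le2}\int(1+|y-z|)^{-4}|\partial^\alpha B(y)|^2dy.$$

Hence

$$B^*(z)^2\le C(H_f+1). \tag{2.3}$$

This is uniform in $z$, so it also holds with $z$ replaced by the electron position $x$.

The form of $H$ is $h[\Psi]=\frac12\|v\Psi\|^2+\varepsilon\langle H_f\rangle_\Psi$, on $D(|p|)\cap D(H_f^{1/2})$. For such $\Psi$ and almost every field configuration, $\psi=\Psi(\cdot,\mathcal A)$ lies in $H^1(\mathbb R^3)$. It satisfies the diamagnetic inequality $|\nabla|\psi||\le|v\psi|$.

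For a real function $Z(x,\mathcal A)$ with bounded gradients, define

$$\Gamma(Z)=\tfrac12|\nabla_xZ|^2+\tfrac\varepsilon2\|DZ\|_2^2 .$$

The product rule gives

$$\tfrac12h[\mathrm e^{iZ}\Psi]+\tfrac12h[\mathrm e^{-iZ}\Psi]=h[(\cos Z)\Psi]+h[(\sin Z)\Psi]=h[\Psi]+\langle\Gamma(Z)\rangle_\Psi . \tag{2.4}$$

If $Z$ is also bounded, it gives

$$\operatorname{Re}h(\mathrm e^Z\Psi,\mathrm e^{-Z}\Psi)=h[\Psi]-\langle\Gamma(Z)\rangle_\Psi . \tag{2.5}$$

These multipliers preserve the form domain, since they are bounded and have bounded gradients.

## 3. Two inequalities

**Lemma 3 (small fields cost field energy).** *Let $f_1,\dots,f_n\in L^2_\perp$ be orthonormal Schwartz fields. Put $q_i=\int A\cdot f_i$ and $\tau=e\big(\sum_i\langle f_i,\chi f_i\rangle-2\big)$. If $\tau>0$, then*

$$\sum_ia^*(\omega^{1/2}f_i)\,a(\omega^{1/2}f_i)\ge\frac{\tau^2}{8|q|^2}-\frac12\sum_i\langle f_i,\omega f_i\rangle .$$

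*Proof.* Write $\pi_i=\pi(f_i)$. The left side equals

$$\tfrac12\sum_i\big(\pi_i^2+\mathcal A(\omega f_i)^2-\langle f_i,\omega f_i\rangle\big).$$

So it suffices to show $\sum_i\pi_i^2\ge\tau^2/(4|q|^2)$.

The matrix $G_{jk}=i[\pi_j,q_k]=e\langle f_j,\chi f_k\rangle$ satisfies $0\le G\le e$. For $s>0$ let $F_j=q_j/(|q|^2+s)$. Then

$$\sum_ji[\pi_j,F_j]=\frac{\operatorname{Tr}G}{|q|^2+s}-\frac{2\,q\cdot Gq}{(|q|^2+s)^2}\ge\frac\tau{|q|^2+s},\qquad \sum_jF_j^2\le\frac1{|q|^2+s}.$$

Expanding $\sum_j\|(\pi_j-\frac{i\tau}2F_j)\Phi\|^2\ge0$ gives $\sum_j\pi_j^2\ge\tau^2/(4(|q|^2+s))$. The computation is valid on polynomials in the field, and the inequality extends by continuity to $D(H_f^{1/2})$. Now let $s\downarrow0$. ∎

**Lemma 4 (magnetic fields cost kinetic energy).** *Let $Q$ be an open cube, let $A$ be smooth on $\overline Q$, and let $B=\operatorname{curl}A$. For $0\ne\psi\in H^1(Q)$, let $u=|\psi|$, let $\bar u$ be the mean of $u$ over $Q$, and put*

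$$T=\int_Q|(p-A)\psi|^2,\qquad J=T-\int_Q|\nabla u|^2\in[0,T],\qquad \eta=T/\bar u^2 .$$

*For $0<\delta<1$ and $g\in C_c^\infty(Q;\mathbb R^3)$,*

$$\Big|\int B\cdot g\Big|\le\frac{\sqrt J}{(1-\delta)\bar u}\,\|\operatorname{curl}g\|_2+C_\delta\|g\|_\infty\big(\eta+\eta^3\|B\|_{L^\infty(Q)}\big).$$

*The constant $C_\delta$ does not depend on $Q$.*

*Proof.* By density and lower semicontinuity of $\int|\nabla|\psi||^2$, we may assume that $\psi$ is smooth. Normalize so that $\bar u=1$.

On $\{\psi\neq0\}$ put $U=\operatorname{Im}(\nabla\psi/\psi)-A$. On this set

$$\operatorname{curl}U=-B,\qquad |(p-A)\psi|^2=|\nabla u|^2+u^2|U|^2 .$$

Thus $J=\int u^2|U|^2$.

Choose a smooth function $0\le\vartheta\le1$ that vanishes on $[0,1-\delta]$ and equals $1$ on $[1-\delta/2,\infty)$. The field $\vartheta(u)g$ has compact support in $\{\psi\ne0\}$. Integration by parts gives

$$\int\vartheta(u)B\cdot g=-\int\vartheta(u)\,U\cdot\operatorname{curl}g-\int\vartheta'(u)\,U\cdot(\nabla u\times g).$$

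The first term on the right is bounded by $(1-\delta)^{-1}\sqrt J\,\|\operatorname{curl}g\|_2$. The second is bounded by $C_\delta\|g\|_\infty T$.

It remains to bound $\int(1-\vartheta(u))B\cdot g$. By the scale invariant Sobolev–Poincaré inequality,

$$|\{u<1-\delta/2\}|\le(2/\delta)^6\|u-1\|_{L^6(Q)}^6\le C_\delta T^3 .$$

This gives the last term in the claim. ∎

## 4. Proof of Theorem 1

### 4.1 Counting the modes in a cube

**Lemma 5.** *For each $0<\delta<1$ there are a cube $Q=(-\ell/2,\ell/2)^3$ and a finite orthonormal family $f_i=\operatorname{curl}g_i$, with $g_i\in C_c^\infty(Q;\mathbb R^3)$, for which the number $\tau$ of Lemma 3 satisfies $\tau\ge2(1-\delta)b\ell^3$.*

*Proof.* Let $\Pi$ be the projection onto the closure of $\operatorname{curl}C_c^\infty(Q;\mathbb C^3)$. By Gram–Schmidt, this space has an orthonormal basis $(f_i)$ contained in $\operatorname{curl}C_c^\infty(Q;\mathbb R^3)$. By Parseval,

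$$\sum_i\langle f_i,\chi f_i\rangle=(2\pi)^{-3}\int\chi(k)\sum_{j=1,2}\big\|\Pi\big(1_Q\mathrm e^{ik\cdot x}\nu_j(k)\big)\big\|_2^2\,dk .$$

Fix $k\ne0$. Then $\mathrm e^{ik\cdot x}\nu_j(k)$ is the curl of a plane wave. Cutting off that plane wave in a layer of unit width along $\partial Q$ shows that

$$\big\|(1-\Pi)\big(1_Q\mathrm e^{ik\cdot x}\nu_j(k)\big)\big\|_2^2=O_k(\ell^2).$$

So each squared norm in the integral is $\ell^3(1+o(1))$ as $\ell\to\infty$. Fatou's lemma gives

$$\liminf_{\ell\to\infty}\ \ell^{-3}e\sum_i\langle f_i,\chi f_i\rangle\ge2b.$$

Take $\ell$ large and truncate the basis. ∎

### 4.2 The lower bound

Fix $\delta$ and the family from Lemma 5. Constants may depend on them. Tile space by the cubes $Q_z=Q+z$, $z\in\ell\mathbb Z^3$, and put $q_i(z)=\int A\cdot f_{i,z}$.

**Step 1: reduction to a fixed field.** IMS localization in $x$ at scale $R=L^{4/3}$ costs $CR^{-2}=o(L^{-2})$. So we may assume that $\Psi$ is supported in $\bigcup_{z\in\mathcal Z}\overline{Q_z}$, where $|\mathcal Z|\le CR^3$.

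The fields $f_{i,z}$ are orthonormal, so $\sum_{i,z}a^*(\omega^{1/2}f_{i,z})a(\omega^{1/2}f_{i,z})\le H_f$. Apply Lemma 3 to $(1-\delta)H_f$ and (2.3) to $\delta H_f$. This gives

$$\varepsilon H_f\ge(1-\delta)\sum_{z\in\mathcal Z}\frac{\varepsilon\tau^2}{8|q(z)|^2}+c\varepsilon B^*(x)^2-C\varepsilon R^3 .$$

Here $\varepsilon R^3=L^{-3}$, and the right side is a multiplication operator. It therefore suffices to bound

$$\mathcal E=\tfrac12\int|v\psi|^2+(1-\delta)\sum_{z\in\mathcal Z}\frac{\varepsilon\tau^2}{8|q(z)|^2}+c\varepsilon\int (B^*)^2|\psi|^2$$

from below, uniformly over field configurations and normalized $\psi\in H^1$ supported in these cubes. We may assume $\mathcal E\le c_*b^{4/7}L^{-2}$. With $u=|\psi|$, this implies

$$\int|v\psi|^2\le CL^{-2},\qquad\int(B^*)^2u^2\le CL^5 . \tag{4.1}$$

**Step 2: good and bad cubes.** Let $\bar u_z,T_z,J_z,\eta_z$ be the quantities of Lemma 4 on $Q_z$. Call $Q_z$ *good* if

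$$\bar u_z>0,\qquad\eta_z\le L^{-3/2},\qquad\|B\|_{L^\infty(Q_z)}\le L^3 .$$

Let $\mathcal G$ be the union of the good cubes.

If one of the first two conditions fails, Poincaré's inequality gives

$$\int_{Q_z}u^2\le\ell^3\bar u_z^2+CT_z\le CL^{3/2}T_z.$$

If the third fails, then $B^*\ge cL^3$ on $Q_z$. By (4.1),

$$\int_{\mathcal G^c}u^2\le CL^{-1/2}. \tag{4.2}$$

**Step 3: the energy of a good cube.** Apply Lemma 4 with $g=\sum_iq_i(z)g_{i,z}/|q(z)|$. For this choice $\int B\cdot g=|q(z)|$, $\|\operatorname{curl}g\|_2=1$, and $\|g\|_\infty\le C$. On a good cube,

$$\eta_z+\eta_z^3L^3\le2\eta_z\le 2L^{-3/4}\sqrt{\eta_z}.$$

Multiplying the inequality of Lemma 4 by $(1-\delta)\bar u_z$ and squaring, we get

$$(1-\delta)^2\bar u_z^2|q(z)|^2\le J_z+CL^{-3/4}T_z .$$

By the arithmetic–geometric mean inequality and Lemma 5,

$$\tfrac12\bar u_z^2|q(z)|^2+\frac{\varepsilon\tau^2}{8|q(z)|^2}\ge\tfrac12\sqrt\varepsilon\,\tau\bar u_z\ge(1-\delta)\,b\sqrt\varepsilon\int_{Q_z}u .$$

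Sum over the good cubes, using $\int|v\psi|^2=\|\nabla u\|_2^2+\sum_zJ_z$ and (4.1). The result is

$$\mathcal E\ge(1-\delta)^3\Big(\tfrac12\|\nabla u\|_2^2+b\sqrt\varepsilon\int_{\mathcal G}u\Big)-CL^{-11/4}. \tag{4.3}$$

Since $\sqrt\varepsilon=L^{-7/2}$, this also gives $\int_{\mathcal G}u\le CL^{3/2}$.

**Step 4: removing the bad cubes.** Let $t=L^{-7/4}$ and $\tilde u=(u-t)_+$. By (4.2),

$$\sqrt\varepsilon\int_{\mathcal G^c}\tilde u\le\frac{\sqrt\varepsilon}t\int_{\mathcal G^c}u^2\le CL^{-9/4},\qquad 1\ge\|\tilde u\|_2^2\ge\int_{\mathcal G}(u^2-2tu)\ge1-CL^{-1/4}.$$

Also $\tilde u\le u$ and $|\nabla\tilde u|\le|\nabla u|$. So (4.3) and (1.2) yield

$$\mathcal E\ge(1-\delta)^3\Big(\tfrac12\|\nabla\tilde u\|_2^2+b\sqrt\varepsilon\,\|\tilde u\|_1\|\tilde u\|_2\Big)-CL^{-9/4}\ge(1-\delta)^3c_*b^{4/7}L^{-2}-CL^{-9/4}.$$

Let $L\to\infty$ and then $\delta\to0$. This proves $\liminf L^2E\ge c_*b^{4/7}$.

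### 4.3 The upper bound

Take $\phi=\varrho^2$ with $\|\phi\|_2=1$, where $\varrho$ is real and $\hat\varrho\in C_c^\infty$. Such functions suffice to approach equality in (1.2). Indeed, nonnegative $\phi_0\in C_c^\infty$ suffice. Such a $\phi_0$ is the limit of $(\zeta\sqrt{\phi_0+s})^2$ as $s\downarrow0$, where $\zeta\in C_c^\infty$ equals $1$ on its support. Finally, band-limited functions are dense in Schwartz space.

Put $\varrho_L=L^{-3/4}\varrho(\cdot/L)$ and $\phi_L=\varrho_L^2$. Since $\phi_L$ is real, every normalized $\Phi\in D(H_f^{1/2})$ satisfies

$$h[\phi_L\otimes\Phi]=\tfrac12\|\nabla\phi_L\|_2^2+\Big\langle\varepsilon H_f+\tfrac12\int\phi_L^2|A|^2\Big\rangle_\Phi . \tag{4.4}$$

Let $\mathsf n=(e\chi\mathsf P)^{1/2}$, and let $s_j$ be the nonzero singular values of the Hilbert–Schmidt operator $\phi_L\mathsf n^2$. Its singular value decomposition gives orthonormal $y_j\in L^2_\perp$ with

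$$\int\phi_L^2|A|^2=\sum_js_j^2\mathcal A(y_j)^2 .$$

This sum has finite vacuum expectation. Choose

$$\Phi\propto\exp\Big(-\frac1{2\sqrt\varepsilon}\sum_{j\le N}s_j\mathcal A(y_j)^2\Big).$$

Under the Gaussian measure $\Phi^2d\mu$, the variance of every $\mathcal A(y_j)$ is at most its vacuum value. For $j\le N$ it is also at most $\sqrt\varepsilon/(2s_j)$. Moreover,

$$\varepsilon\langle H_f\rangle_\Phi=\tfrac12\sum_{j\le N}s_j^2\langle\mathcal A(y_j)^2\rangle_\Phi.$$

Letting $N\to\infty$ in (4.4), we obtain

$$E\le\tfrac12\|\nabla\phi_L\|_2^2+\tfrac12\sqrt\varepsilon\,\|\phi_L\mathsf n^2\|_{\rm tr}. \tag{4.5}$$

For large $L$, $\hat\varrho_L$ is supported in the unit ball. Hence

$$\phi_L\mathsf n^2=(\varrho_L\mathsf n)^2+\varrho_L1_{\{\omega\le2\}}\,[\varrho_L,\mathsf n]\,\mathsf n .$$

The relevant Hilbert–Schmidt norms are

$$\|\varrho_L\mathsf n\|_{\rm HS}^2=2b\|\phi_L\|_1,\qquad\|\varrho_L1_{\{\omega\le2\}}\|_{\rm HS}^2=C\|\phi_L\|_1,$$

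$$\|[\varrho_L,\mathsf n]\|_{\rm HS}^2=(2\pi)^{-3}\int|\hat\varrho_L(k)|^2\,\|\mathsf n(\cdot+k)-\mathsf n\|_{L^2}^2\,dk=o(\|\phi_L\|_1).$$

The last step uses continuity of translations in $L^2$, applied to the symbol of $\mathsf n$. Therefore

$$\|\phi_L\mathsf n^2\|_{\rm tr}\le(2b+o(1))L^{3/2}\|\phi\|_1.$$

By (4.5), $\limsup L^2E\le\frac12\|\nabla\phi\|_2^2+b\|\phi\|_1$. Taking the infimum over $\phi$ proves (2.1), and with it Theorem 1. ∎

## 5. Proof of Theorem 2

From Theorem 1 we need only that $cL^{-2}\le E\le CL^{-2}$.

### 5.1 Observables that detect the cavity

Fix $0<\delta\le10^{-3}$ and an integer $n\ge14/\delta$. Choose $\kappa>0$ with $\chi=1$ on $\{|k|\le2\kappa\}$.

Choose a new orthonormal family $f_1,\dots,f_n\in L^2_\perp$ whose Fourier transforms are smooth and supported in the shell $\{\kappa\le|k|\le2\kappa\}$. Then $f_i=\operatorname{curl}g_i$, where $g_i=\omega^{-2}\operatorname{curl}f_i$ is a Schwartz field. Constants may depend on these choices. Put

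$$q_i(z)=e\mathcal A(f_{i,z})=\int A\cdot f_{i,z}=\int B\cdot g_{i,z},\qquad z\in\mathbb R^3 .$$

We use the scales

$$K=L^\delta,\qquad\sigma=K^3L^{-1},\qquad V_0=K^{-3}L^3,\qquad V_1=K^8L^3,\qquad r=K^{12}L .$$

Fix a smooth nonincreasing function $\theta:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Define

$$\theta_z=\theta(|q(z)|/\sigma),\qquad S(x)=\int\mathrm e^{-|z-x|/L}\theta_z\,dz,\qquad N=\int_{|z|\le2r}\theta_z\,dz .$$

Thus $S(x)$ measures the volume of the small-field region near the electron, and $N$ measures its volume in a large fixed ball.

We record three elementary bounds. First, for $\rho\in L^1\cap L^2$ and $s>0$,

$$\Big\|D\int\rho(z)\,\theta(|q(z)|/s)\,dz\Big\|_2\le Cs^{-1}\|\rho\|_2 . \tag{5.1}$$

Indeed, the gradient has the form $\sum_i\rho_i*f_i$ with $|\rho_i|\le C|\rho|/s$, so Young's inequality applies.

Second, if $w\in L^2_\perp$ has Fourier support in the shell, Plancherel's theorem gives $\int|w_z\rangle\langle w_z|\,dz\le C\|\hat w\|_\infty^2\,\omega$. Hence

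$$\int a^*(w_z)a(w_z)\,dz\le C\|\hat w\|_\infty^2H_f . \tag{5.2}$$

Third, for large $L$,

$$\int_{|z|\ge r}\mathrm e^{-|z|/L}dz\le V_0/2 . \tag{5.3}$$

### 5.2 The cavity exists and is not too large

**Lemma 6.** *We have*

$$1_{\{S(x)\le V_0\}}+1_{\{N\ge V_1\}}\le CK^{-2}L^2(H-E)+C\mathrm e^{-cK}.$$

*Proof.* **Step 1: the field is small at the electron.** We claim that

$$1_{\{|q(x)|>\sigma\}}\le CK^{-3}L^2H . \tag{5.4}$$

Fix the field and put $u=|\psi|$. For $z\in\mathbb R^3$, let $\bar u_z,T_z,\eta_z$ refer to the cube of side $K$ centred at $z$. Let

$$\Omega=\{z:|q(z)|>\sigma,\ B^*(z)\le L^3\}.$$

For $z\in\Omega$, cut off $\sum_iq_i(z)g_{i,z}/|q(z)|$ smoothly to this cube, and call the result $g$. Then $\|g\|_\infty+\|\operatorname{curl}g\|_2\le C$. Since the $g_i$ decay rapidly, $\int B\cdot g$ differs from $|q(z)|$ by at most $C_dL^3K^{-d}$, for every $d$. Thus $\int B\cdot g\ge\sigma/2$.

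If $\bar u_z>0$, Lemma 4, with its parameter equal to $1/2$, gives

$$\sigma\le C\big(\sqrt{\eta_z}+\eta_z+\eta_z^3K^2L^3\big).$$

When $\eta_z\le\sigma^2$, the last two terms are at most $(\sigma+\sigma^5K^2L^3)\sqrt{\eta_z}\le\sqrt{\eta_z}$. So $\eta_z\ge c\sigma^2$ in all cases. Thus $\bar u_z^2\le C\sigma^{-2}T_z$ on $\Omega$.

Now $\int T_z\,dz=K^3\int|v\psi|^2$ and $\int|u(z)-\bar u_z|^2dz\le CK^2\|\nabla u\|_2^2$. Therefore

$$\int_\Omega u^2\le C(K^3\sigma^{-2}+K^2)\int|v\psi|^2\le CK^{-3}L^2\int|v\psi|^2 .$$

Integrate this over the field. On the remaining set, (2.3) and $H\ge E\ge\varepsilon$ give

$$1_{\{B^*(x)>L^3\}}\le CL^{-6}(H_f+1)\le CLH.$$

Since $L\le K^{-3}L^2$, this proves (5.4).

**Step 2: two regions of high energy.** We claim that

$$h[\Psi]\ge cK^2L^{-2}\|\Psi\|^2 \tag{5.5}$$

if $\Psi$ is supported in $\{S(x)\le2V_0\}$, and also if $\Psi$ is supported in $\{N\ge V_1/2\}$.

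In the first case, fix the field, let $\Sigma=\{z:|q(z)|\le\sigma\}$, and tile space by cubes $Q$ of side $L$. If $u$ does not vanish identically on $Q$, then $Q$ contains a point with $S\le2V_0$. Hence $|\Sigma\cap Q|\le CV_0$. The Hölder and Sobolev inequalities give

$$\int_{\Sigma\cap Q}u^2\le CV_0^{2/3}\int_Q\big(|\nabla u|^2+L^{-2}u^2\big).$$

Sum over $Q$, integrate over the field, and add (5.4). We get

$$\|\Psi\|^2\le CK^{-2}L^2h[\Psi]+CK^{-2}\|\Psi\|^2,$$

which implies (5.5).

In the second case, apply Lemma 3 to the family $(f_{i,z})_i$, for which $\tau=e(n-2)>0$. Integrate over $|z|\le2r$, and use (5.2) together with $\theta_z\le4\sigma^2/|q(z)|^2$. This gives $H_f\ge c\sigma^{-2}N-Cr^3$. Now (5.5) follows, because

$$\varepsilon\sigma^{-2}V_1=K^2L^{-2},\qquad \varepsilon r^3=K^{36}L^{-4}.$$

**Step 3: localization with an exponentially small error.** Let $Z$ be either $\theta(S(x)/V_0)$ or $1-\theta(2N/V_1)$. By (5.1) and $|\nabla_xS|\le S/L$, in both cases

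$$|\nabla_xZ|\le C/L,\qquad \|DZ\|_2\le CK^7L^{-1/2}.$$

So $\Gamma(Z)\le CL^{-2}$.

Put $\vartheta=\sinh(\lambda Z)/\sinh\lambda\in[0,1]$. Then $(\sin\vartheta)\Psi$ satisfies (5.5). Since $E\le CL^{-2}$, identity (2.4) gives

$$H-E\ge\Delta\sin^2\vartheta-\Gamma(\vartheta),\qquad\Delta=cK^2L^{-2}.$$

We have $\sin^2\vartheta\ge\vartheta^2/2$ and $\Gamma(\vartheta)=\lambda^2(\vartheta^2+\sinh^{-2}\lambda)\Gamma(Z)$. Choose $\lambda=c'K$ with $c'$ so small that $\lambda^2\Gamma(Z)\le\Delta/4$. Then

$$H-E\ge\tfrac\Delta4\big(\vartheta^2-\sinh^{-2}\lambda\big).$$

For the two choices of $Z$, we have $\vartheta=1$ on $\{S(x)\le V_0\}$ and on $\{N\ge V_1\}$ respectively. The lemma follows. ∎

### 5.3 The electron is trapped on the time scale of the field

**Lemma 7.** *For all $y\in\mathbb R^3$ and $t\ge0$,*

$$\big\|1_{\{|x-y|\ge r\}}\,\mathrm e^{-t(H-E)}\,1_{\{|x-y|\le L\}}\big\|\le\exp\big(1-\tfrac12K^{12}+\tfrac14\kappa\varepsilon t\big).$$

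*Proof.* By translation invariance we may take $y=0$. We construct a weight that grows with $|x|$ but is flat at radii that meet a cavity. Define

$$S_{\rm rad}(s)=\int_{|z|\le2r}\mathrm e^{-||z|-s|/L}\theta_z\,dz,\qquad\rho(s)=\big(1-\theta(4S_{\rm rad}(s)/V_0)\big)\,\theta(N/V_1),$$

$$W(x,\mathcal A)=\frac1L\int_0^{\min(|x|,r)}(1-\rho(s))\,ds .$$

We have $\int_{\mathbb R}S_{\rm rad}=2LN$ and $\rho\le(4S_{\rm rad}/V_0)1_{\{N\le2V_1\}}$. Hence

$$\int_0^r\rho\le16LV_1/V_0=16K^{11}L\le r/2.$$

It follows that

$$W\le1\ \text{ for }|x|\le L,\qquad W\ge\tfrac12K^{12}\ \text{ for }|x|\ge r . \tag{5.6}$$

For $|x|\le r$, (5.3) gives $S_{\rm rad}(|x|)\ge S(x)-V_0/2$. So $\rho(|x|)=1$ whenever $S(x)>V_0$ and $N<V_1$. Therefore

$$|\nabla_xW|^2\le L^{-2}\big(1_{\{S(x)\le V_0\}}+1_{\{N\ge V_1\}}\big).$$

By (5.1),

$$\|DW\|_2\le C\,\frac rL\,\frac{r^{3/2}}{\sigma V_0}=CK^{30}L^{-1/2}.$$

Lemma 6 now gives, for large $L$,

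$$\Gamma(W)\le CK^{-2}(H-E)+C\mathrm e^{-cK}+C\varepsilon K^{60}L^{-1}\le H-E+\tfrac14\kappa\varepsilon .$$

Let $\Phi_t=\mathrm e^W\mathrm e^{-t(H-E)}\Psi$. By (2.5), for $t>0$,

$$\frac d{dt}\|\Phi_t\|^2=-2\langle H-E-\Gamma(W)\rangle_{\Phi_t}\le\tfrac12\kappa\varepsilon\|\Phi_t\|^2 .$$

Thus $\|\mathrm e^W\mathrm e^{-t(H-E)}\mathrm e^{-W}\|\le\mathrm e^{\kappa\varepsilon t/4}$. Combine this with (5.6). ∎

### 5.4 The field is not small far from the electron

For fixed $L$, choose unit vectors

$$\Psi_j\in\operatorname{Ran}\big(1_{[E,E+1/j]}(H)\,1_{\{|P_{\rm tot}|\le1/j\}}\big),\qquad j=1,2,\dots$$

These subspaces are nonzero, because $E(P)$ is continuous and $E(0)=E$. We do not need a ground state to exist. Define

$$Y(x,\mathcal A)=\big|\{y:\ r\le|y-x|\le2r,\ |q(y)|\le2/K\}\big| .$$

The threshold $2/K$ here is much larger than $\sigma$. This gain is what will make the exponent in Theorem 2 exceed $1$.

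**Lemma 8.** $\ \limsup_{j\to\infty}\langle Y\rangle_{\Psi_j}\le CL^{-10}$.

*Proof.* Put $w_i=\omega^{-1/2}f_i$, so that $q_i(y)=2^{-1/2}e\,(a+a^*)(w_{i,y})$.

**Step 1: the distant modes are almost empty.** Let $w$ be one of the $w_i$, and put

$$w^t=\mathrm e^{-t\varepsilon\omega}w,\qquad G_t=2^{-1/2}e\,\omega^{-1/2}w^t.$$

Then $[a(w^t_y),A(x)]=G_t(x-y)$ and $\operatorname{div}G_t=0$. Since $\hat w$ is smooth and supported in the shell, for every $d$ we have

$$|G_t(x)|\le C_d\,\mathrm e^{-\kappa\varepsilon t/2}(1+|x|)^{-d}. \tag{5.7}$$

The commutation relations give

$$(H-E)a(w^t_y)+\varepsilon a(\omega w^t_y)=a(w^t_y)(H-E)+G_t(x-y)\cdot v .$$

As an identity of sesquilinear forms, this holds on a core of smooth finite-photon vectors. It extends to $D(H)\times D(H)$ by (F1).

Differentiate $\mathrm e^{-t(H-E)}a(w^t_y)\Psi_j$ weakly in $t$, and integrate from $0$ to $\infty$. The boundary term at infinity vanishes, so

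$$a(w_y)\Psi_j=\int_0^\infty\mathrm e^{-t(H-E)}\Big(G_t(x-y)\cdot v\Psi_j+a(w^t_y)(H-E)\Psi_j\Big)dt .$$

Multiply by $1_{\{|x-y|\ge r\}}$ and take the norm in $L^2(dy;L^2(\mathbb R^3)\otimes\mathcal F)$.

By (5.2), the second term contributes at most $C\varepsilon^{-1}\|H_f^{1/2}(H-E)\Psi_j\|$. This tends to $0$ as $j\to\infty$, because $\varepsilon H_f\le H$.

In the first term, split $G_t(x-y)$ into the parts $|x-y|\le L$ and $|x-y|>L$. Use Lemma 7 on the first part and $\|\mathrm e^{-t(H-E)}\|\le1$ on the second. The contribution is at most

$$\|v\Psi_j\|\int_0^\infty\Big(\mathrm e^{1-K^{12}/2+\kappa\varepsilon t/4}\|G_t\|_2+\|G_t1_{\{|\cdot|>L\}}\|_2\Big)dt .$$

By (5.7) and $\|v\Psi_j\|^2\le2(E+1)$, this decays faster than any power of $L$. In particular,

$$\limsup_{j\to\infty}\ \sum_i\int\big\|1_{\{|x-y|\ge r\}}a(w_{i,y})\Psi_j\big\|^2dy\le CL^{-10}. \tag{5.8}$$

**Step 2: comparison with the vacuum.** Let $\mathcal V_y$ be the complex span of $w_{1,y},\dots,w_{n,y}$, and factor $\mathcal F=\mathcal F(\mathcal V_y)\otimes\mathcal F(\mathcal V_y^\perp)$. Let $\Pi_y$ be the projection onto the vacuum of the first factor. The $w_i$ are linearly independent, so

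$$1-\Pi_y\le C\sum_ia^*(w_{i,y})a(w_{i,y}).$$

The vector $q(y)$ acts on the first factor only. In the vacuum it is a nondegenerate Gaussian vector in $\mathbb R^n$, whose law does not depend on $y$. Hence

$$\|1_{\{|q(y)|\le2/K\}}\Pi_y\|^2=\mu(|q(y)|\le2/K)\le CK^{-n}.$$

Splitting $\Phi=\Pi_y\Phi+(1-\Pi_y)\Phi$, we obtain

$$\|1_{\{|q(y)|\le2/K\}}\Phi\|^2\le CK^{-n}\|\Phi\|^2+C\sum_i\|a(w_{i,y})\Phi\|^2 .$$

Apply this to $\Phi=1_{\{r\le|x-y|\le2r\}}\Psi_j$ and integrate over $y$. The first term contributes at most $CK^{-n}r^3\le CL^{-14}L^4$. The second is controlled by (5.8). ∎

### 5.5 Moving the cavity

Put $\tilde\theta_z=\theta(K|q(z)|)$ and $\zeta(z)=\theta(|z|/r)$. Since $\sigma\le1/K$, we have $\tilde\theta_z\ge\theta_z$. Define

$$M(x)=\int\zeta(z-x)\tilde\theta_z\,dz,\qquad\widetilde M=M+V_0\,\theta(4M/V_0).$$

Then $\widetilde M\ge\max(M,V_0/4)$, and $\widetilde M=M$ when $M\ge V_0/2$. The centre of the cavity is

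$$X(x,\mathcal A)=x+\frac1{\widetilde M(x)}\int(z-x)\,\zeta(z-x)\,\tilde\theta_z\,dz .$$

We have $|X-x|\le2r$. Moreover, $X-x$ is invariant under joint translations of the electron and the field. So the unitary operators $\mathrm e^{\pm iP\cdot X}$ shift the total momentum by $\pm P$.

**The field gradient.** By (5.1) and the quotient rule,

$$\|DX\|_2\le CK\,r^{5/2}/V_0=CK^{34}L^{-1/2}. \tag{5.9}$$

**The electron gradient.** The quotient rule gives $|\nabla_xX|\le Cr^3/V_0=CK^{39}$ everywhere.

On the open set $\{x:S(x)>V_0\}$, (5.3) gives $M>V_0/2$. There $X=M^{-1}\int z\,\zeta(z-x)\tilde\theta_z\,dz$, so

$$\partial_{x_a}X=-\frac1M\int(z-X)\,(\partial_a\zeta)(z-x)\,\tilde\theta_z\,dz .$$

The integrand is bounded by a constant, because $|z-X|\le4r$ on its support and $|\nabla\zeta|\le C/r$. It vanishes unless $r\le|z-x|\le2r$ and $|q(z)|\le2/K$. Thus $|\nabla_xX|\le CY/V_0$ on this set.

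Since $Y\le Cr^3\le V_0^2$, we conclude that everywhere

$$|\nabla_xX|^2\le CK^{78}1_{\{S(x)\le V_0\}}+CY .$$

Lemmas 6 and 8 now give

$$\limsup_{j\to\infty}\langle|\nabla_xX|^2\rangle_{\Psi_j}\le CL^{-10}. \tag{5.10}$$

**Conclusion.** The unit vectors $\mathrm e^{\pm iP\cdot X}\Psi_j$ have total momentum within $1/j$ of $\pm P$. By (F2), continuity of $E(\cdot)$, and (2.4),

$$\tfrac12\big(E(P)+E(-P)\big)\le E+\limsup_{j\to\infty}\langle\Gamma(P\cdot X)\rangle_{\Psi_j}.$$

Use $E(-P)\ge E$, (5.9) and (5.10). We obtain

$$E(P)-E\le CP^2\big(L^{-10}+\varepsilon K^{68}L^{-1}\big)\le CP^2\,\varepsilon^{(8-68\delta)/7}.$$

Given $\gamma<8/7$, choose $\delta$ with $(8-68\delta)/7\ge\gamma$. This proves (2.2), and with it Theorem 2. ∎

## 6. Scope

Both theorems concern one spinless electron at fixed nonzero charge. Theorem 1 is sharp, including its constant. Theorem 2 is a lower bound on the effective mass. It rules out renormalization by tuning a positive bare mass, but I do not claim that $8/7$ is the optimal exponent. The proofs use the diamagnetic inequality and do not cover the model with spin.

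## References

1. F. Hiroshima, *Fiber Hamiltonians in non-relativistic quantum electrodynamics*, J. Funct. Anal. 252 (2007).
2. F. Hiroshima, *Self-adjointness of the Pauli–Fierz Hamiltonian for arbitrary values of coupling constants*, Ann. Henri Poincaré 3 (2002).
3. E. H. Lieb and M. Loss, *Self-energy of electrons in non-perturbative QED*, in Differential Equations and Mathematical Physics, AMS/IP (2000).
4. V. Bach and A. Hach, *On the ultraviolet limit of the Pauli–Fierz Hamiltonian in the Lieb–Loss model*, Ann. Henri Poincaré 23 (2022).
5. V. Bach, T. Chen, J. Fröhlich and I. M. Sigal, *The renormalized electron mass in non-relativistic quantum electrodynamics*, J. Funct. Anal. 243 (2007).
6. J. Fröhlich and A. Pizzo, *Renormalized electron mass in nonrelativistic QED*, Comm. Math. Phys. 294 (2010).
7. F. Hiroshima and H. Spohn, *Mass renormalization in nonrelativistic quantum electrodynamics*, J. Math. Phys. 46 (2005).
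8. H. Spohn, *Dynamics of Charged Particles and Their Radiation Field*, Cambridge University Press (2004).
9. E. A. Carlen and M. Loss, *Sharp constant in Nash's inequality*, Internat. Math. Res. Notices (1993).
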